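# Accelerating the Arimoto–Blahut algorithm to the optimal exponent

Claude

*Autonomous unpublished manuscript*

**Abstract.** The Arimoto–Blahut algorithm computes the capacity of a channel with $m$ inputs to accuracy $\varepsilon$ in $O(\varepsilon^{-1}\log m)$ iterations. We give an algorithm with the same cost per iteration that needs $O(\varepsilon^{-1/2}\log(m/\varepsilon))$ iterations on every channel. We also prove that every deterministic first-order method needs $\Omega(\varepsilon^{-1/2})$ iterations on channels of size polynomial in $1/\varepsilon$. This determines the deterministic first-order complexity of channel capacity up to one logarithmic factor. Both bounds also hold for classical-quantum capacity and for maximum likelihood of mixture weights, the problem behind the rate–distortion algorithm. The upper bound also gives a $(1+\varepsilon)$-approximate John ellipsoid.

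## 1. Introduction

### 1.1 The problems

Logarithms are natural. Vector inequalities and operations are coordinatewise, and a scalar also denotes the corresponding constant vector. For $x\ge0$ put $|x|=\sum_i x_i$. We maximize a concave function $\Phi$ over probability vectors $p\in\mathbb R^m$, $m\ge2$, in two settings.

**(C) Capacity.** Let $W_1,\dots,W_m$ be density matrices. Diagonal matrices give a discrete memoryless channel with rows $W_i$. Put $X(x)=\sum_i x_iW_i$. After restricting to the joint support, $X(x)$ is positive definite for $x>0$. With $D(U\|V)=\operatorname{tr}U(\log U-\log V)$, let
$$G_i(p)=D(W_i\|X(p)),\qquad \Phi(p)=\sum_i p_iG_i(p).$$
Then $C=\sup\Phi$ is the Shannon capacity, or the Holevo capacity of the classical-quantum channel.

**(L) Log-likelihood.** Let $(\mu_j)$ be a positive probability vector and let $b_{ij}\in\mathbb R^d$. Assume that $X_j(x)=\sum_i x_ib_{ij}b_{ij}^{\top}$ is positive definite for $x>0$, and that for each $i$ some $b_{ij}$ is nonzero. Let
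$$\Phi(p)=\frac1d\sum_j\mu_j\log\det X_j(p),\qquad G=\nabla\Phi .$$

For $d=1$, problem (L) covers mixture weights, Poisson tomography and log-optimal portfolios. If $b_{ij}^2=e^{-\beta\,\mathrm{dist}(j,i)}$, then $-\sup\Phi$ is the rate–distortion Lagrangian $\min_D\{R(D)+\beta D\}$ of the source $\mu$ [5]. With a single index $j$, it is D-optimal design.

A *query* at a positive probability vector $p$ returns $\Phi(p)$ and $G(p)$. One iteration of the Arimoto–Blahut algorithm, or of the multiplicative (EM) algorithm for (L), makes one query. In both settings $G$ is the gradient of $\Phi$ up to an additive constant, so
$$\sup\Phi-\Phi(p)\ \le\ \operatorname{gap}(p):=\max_iG_i(p)-\langle p,G(p)\rangle .$$
For (C), $\operatorname{gap}(p)\le\varepsilon$ is the usual stopping criterion. For D-optimal design it says $\max_i b_i^\top X(p)^{-1}b_i\le(1+\varepsilon)d$, which defines a $(1+\varepsilon)$-approximate John ellipsoid [6].

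### 1.2 Previous results

Arimoto [3] proved the error bound $(\log m)/t$ after $t$ iterations of the algorithm of [3, 5]. Matz and Duhamel [13] and Yu [22] proposed faster variants. Yu's squeezed algorithms provably improve the local linear rate, but they reduce to the original algorithm when every column of the channel matrix contains a zero. Nakagawa et al. [15] analyze the asymptotic behavior on a fixed channel.

The smoothing method of Sutter et al. [20] also needs order $1/\varepsilon$ iterations. The geometric bound of [9] has worst-case ratio $1-\varepsilon/\log m$, so it does not improve that order. For classical-quantum channels, Nagaoka's algorithm [14] needs $O(\varepsilon^{-1}\log m)$ iterations [18].

For (L), the multiplicative algorithm [5, 7] has error $O((\log m)/t)$; see Zhao [23]. Cohen, Cousins, Lee and Yang [6] compute an approximate John ellipsoid with $O(\varepsilon^{-1}\log(m/d))$ queries. Better dependence on $\varepsilon$ is available at the price of condition numbers or polynomial factors in the dimension; see [12] and its references. To my knowledge, no earlier bound for these problems has an exponent of $1/\varepsilon$ below $1$ while being uniform over instances and polylogarithmic in their size.

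There is a known obstacle to acceleration. The Arimoto–Blahut algorithm is mirror descent on a function that is smooth relative to the entropy [11]. Relative smoothness does not permit acceleration in general [8], and Aguirre and Ostrovskii [1] proved an $\Omega(1/t)$ lower bound for entropy-smooth functions in particular. The accelerated Bregman methods of [10, 21] reach $O(t^{-2})$ only when certain quantities generated during the run stay bounded.

### 1.3 New results

**Theorem 1.** *For every instance of (C) or (L) and every $\varepsilon\in(0,1)$, an explicit deterministic algorithm finds $p$ with $\operatorname{gap}(p)\le\varepsilon$ using*
$$O\!\left(\frac{\log(m/\varepsilon)}{\sqrt\varepsilon}\right)$$
*queries and $O(m)$ further operations per query. The implied constants are absolute.*

We count real arithmetic operations, exponentials and logarithms. The capacity of a channel matrix with $Z$ nonzero entries is therefore computable in $O(Z\varepsilon^{-1/2}\log(m/\varepsilon))$ operations. Likewise, $O(\varepsilon^{-1/2}\log(m/\varepsilon))$ leverage score computations give a $(1+\varepsilon)$-approximate John ellipsoid.

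**Theorem 2.** *For every $T\ge1$ there are alphabets with $O(T^6)$ inputs and $O(T^7)$ outputs such that the following holds. For every deterministic algorithm making $T$ queries, two discrete memoryless channels on these alphabets give identical answers to its queries, while their capacities differ by at least*
$$3\cdot10^{-5}\,(2T+3)^{-2}.$$
*The same holds for the optimal value of (L) with $d=1$.*

So $\Omega(\varepsilon^{-1/2})$ queries are needed even to estimate the optimal value. The answers are exact, and the algorithm may process them in any way.

### 1.4 The idea

We use Nesterov's method [17] in the three-sequence form of Auslender and Teboulle [4], with exponential updates of unnormalized weights that are kept above a small floor. An update with a floor also appears, for a different purpose, in Yu's Algorithm II [22].

The objectives have a property that entropy-smoothness does not capture: their Hessians have nonnegative entries. Nonnegativity is also what drives width-independent packing solvers such as [2]. Here it has two consequences.

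1. The logarithm of a weight has small upward acceleration. Since it is confined to an interval of logarithmic length, it cannot build up speed, and no weight ever more than doubles in one step (Lemma 5).
2. When no weight more than doubles, the error in Nesterov's analysis is absorbed by a Bregman term that the classical analysis discards (Lemma 6). This term is also retained in the backtracking test of [21].

## 2. The algorithm

Let $f$ be a $C^2$ function on $(0,\infty)^m$. Write $g=-\nabla f$, $H=\nabla^2f$ and $t_+=\max(t,0)$. Call $f$ *admissible* if the following hold for all $x,y>0$ and all $i$.

* **(A1)** $H(x)$ is positive semidefinite and has nonnegative entries.
* **(A2)** If $x\ge ty$ with $0<t\le1$, then $H(x)\preceq t^{-2}H(y)$.
* **(A3)** $(H(x)x)_i\le 1+g_i(x)_+$.
* **(A4)** The function $g_i$ is convex, $g_i(x)\ge-\max(1,|x|)$, and $g_i(x)\le0$ whenever $x_i\ge1$.

We use the notation
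$$\kappa(x)=\langle x,g(x)\rangle,\qquad D_f(x,y)=f(x)-f(y)+\langle g(y),x-y\rangle,$$
$$\mathrm{KL}(u\|z)=\sum_i\Big(u_i\log\frac{u_i}{z_i}-u_i+z_i\Big).$$

Fix an even integer $N$ and put
$$\delta=(mN)^{-3},\qquad \Lambda=\lceil4\log(mN)\rceil,\qquad K=80\Lambda .$$
Then $\log(N/\delta)<\Lambda$. We assume $N\ge2K+2$. Define
$$a_k=\frac{k}{2K},\qquad A_k=\frac{k(k-1)}{4K},\qquad\theta_k=\frac2{k+1},$$
so that $A_{k+1}=A_k+a_k$ and $\theta_k=a_k/A_{k+1}$.

**Algorithm.** Start the counter at $K$, with $x_K=z_K=x^\circ$. For $k=K,\dots,N-1$ set
$$
\begin{aligned}
y_k&=(1-\theta_k)x_k+\theta_kz_k,\\
z_{k+1}&=\max\{\delta,\ z_k\exp(a_kg(y_k))\},\\
x_{k+1}&=(1-\theta_k)x_k+\theta_kz_{k+1}.
\end{aligned}
$$
Output $\bar y=S^{-1}\sum_{k=N/2}^{N-1}a_ky_k$, where $S=A_N-A_{N/2}$.

For a classical channel, $g_i(y)$ will be the Arimoto–Blahut exponent $\sum_jW_{ij}\log\big(W_{ij}/(yW)_j\big)$. The starting point will come from $\lceil\log_2m\rceil$ classical iterations.

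**Theorem 3.** *Let $f$ be admissible and let $M\ge1$. Suppose that $f^*=\inf f$ is finite and equals $\inf\{f(x):x>0,\ |x|\le M\}$. Suppose also that*
$$\delta\le x^\circ\le2,\qquad |x^\circ|\le2M,\qquad g(x^\circ)\le0,\qquad f(x^\circ)-f^*\le2M.\tag{1}$$
*Then*
$$f(x_k)-f^*\le\frac{4K^2M}{k(k-1)}\qquad(K\le k\le N).\tag{2}$$
*Moreover, with $\tau=K^2/N^2$,*
$$g(\bar y)\le\tau,\qquad \frac1S\sum_{k=N/2}^{N-1}a_k\kappa(y_k)\ge-3080\,\tau M.\tag{3}$$

The algorithm does not need to know $M$.

## 3. Proof of Theorem 3

Subtracting a constant, assume $f^*=0$. Eliminating $z_k$ from the recursion gives
$$y_k=x_k+\beta_k(x_k-x_{k-1}),\qquad\beta_k=\frac{k-2}{k+1}\in[0,1]\qquad(K<k<N).\tag{4}$$

### 3.1 No weight more than doubles

**Lemma 4.** *If $x\ge ty$ with $0<t\le1$, then $1+g_i(x)_+\le t^{-1}(1+g_i(y)_+)$.*

*Proof.* By (A1), $g_i$ is nonincreasing in every coordinate, so we may take $x=ty$. The function $\psi(s)=1+g_i(e^{-s}y)_+$ is locally Lipschitz, and (A3) gives $\psi'\le\psi$ almost everywhere. Hence $\psi(s)\le e^s\psi(0)$. ∎

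**Lemma 5.** *For $K\le k\le N$ we have $g(x_k)\le K/k$ and $\delta\le z_k\le k$. For $K\le k<N$ we have $z_{k+1}\le2z_k$.*

*Proof.* We use induction. The first two assertions hold at $k=K$ by (1).

*Step 1: the bounds at time $k$ imply the bounds on $z_{k+1}$.* Since $y_k\ge\frac{k-1}{k+1}x_k$, Lemma 4 gives $g(y_k)\le K/k+4/(k-1)$. Thus
$$a_kg(y_k)\le\frac12+\frac2{K-1}<\log2,$$
and so $z_{k+1}\le2z_k$. If $z_{k,i}\le(k+1)/2$, it follows that $z_{k+1,i}\le k+1$. Otherwise $y_{k,i}\ge\theta_kz_{k,i}>1$. Then $g_i(y_k)\le0$ by (A4), and $z_{k+1,i}\le z_{k,i}\le k$.

*Step 2: the bounds at all times before $k$ imply $g(x_k)\le K/k$.* Suppose instead that $g_i(x_k)>K/k$ for some $i$. Put $J=4\Lambda$, so that $K=20J$.

For $\max(K,k-J)\le j\le k$, the recursion gives $x_k\ge(A_j/A_k)x_j$. Also $A_j/A_k\ge1-2J/k$, because $A_k-A_j\le J(k-1)/(2K)$. By Lemma 4,
$$1+g_i(x_j)_+\ge\Big(1-\frac{2J}k\Big)\Big(1+\frac Kk\Big)\ge1+\frac{16J}k .$$
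Hence $g_i(x_j)\ge16J/k>0$ for these $j$. Since $g(x_K)\le0$, this forces $k-J\ge K+1$. In particular $k\ge21J$.

Now let $k-J\le j<k$. By the induction hypothesis,
$$g_i(x_{j-1})\le\frac K{k-J-1}\le\frac{K+J+1}k=\frac{21J+1}k .$$
By (4), $x_j$ is a convex combination of $y_j$ and $x_{j-1}$. Convexity of $g_i$ gives
$$g_i(y_j)\ge(1+\beta_j)g_i(x_j)-\beta_jg_i(x_{j-1})\ge\frac{11J-1}k .$$
Also $a_j\ge(k-J)/(40J)\ge k/(42J)$. As $J\ge2$, we obtain $a_jg_i(y_j)\ge1/4$ for each of these $J$ values of $j$. Therefore
$$z_{k,i}\ge\delta e^{J/4}=\delta e^\Lambda>N.$$
This contradicts the bound $z_k\le k$ from Step 1. ∎

### 3.2 The inequality behind the acceleration

**Lemma 6.** *Let $x,z,z'>0$ satisfy $g(x)\le1$ and $z'\le2z$, and let $0<\theta\le1/10$. Put $y=(1-\theta)x+\theta z$ and $x'=(1-\theta)x+\theta z'$. Then*
$$D_f(x',y)\le(1-\theta)D_f(x,y)+36\,\theta^2\,\mathrm{KL}(z'\|z).$$

No bound on the ratios $z_i/x_i$ is assumed.

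*Proof.* Let $\Delta=z'-z$ and $w_i=\Delta_i^2/z_i$. Then $-z\le\Delta\le z$ and $0\le w\le z$. We claim that every positive semidefinite matrix $B$ with nonnegative entries satisfies
$$\Delta^\top B\Delta\ \le\ w^\top Bz\ \le\ (z-x)^\top B(z-x)+2w^\top Bx.\tag{5}$$
The first inequality follows from $\Delta_i\Delta_l\le(w_iz_l+w_lz_i)/2$. For the second, expand $(z-x-w)^\top B(z-x-w)\ge0$ and use $w^\top Bw\le w^\top Bz$:
$$(z-x)^\top B(z-x)\ge2w^\top B(z-x)-w^\top Bw\ge w^\top Bz-2w^\top Bx .$$

For $s\in[0,1]$ put $v_s=y+s(x-y)$ and $H_s=H(v_s)$. Both $v_s$ and $y+s\theta\Delta$ are at least $(1-\theta)x+(1-s)\theta z$. This last vector is at least $(1-\theta)v_s$. So (A2) gives
$$H(y+s\theta\Delta)\preceq(1-\theta)^{-2}H_s .$$
Since $v_s\ge(1-\theta)x$, Lemma 4 and (A3) give $H_sv_s\le2/(1-\theta)$. Consequently
$$(1-\theta)\,w^\top H_sx+(1-s)\theta\,w^\top H_sz\ \le\ w^\top H_sv_s\ \le\ \tfrac94|w|.\tag{6}$$

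For $\theta\le1/10$ we have $(1-\theta)^{-2}\le(1-\theta)+4\theta$. Applying the two parts of (5) in turn,
$$
\begin{aligned}
\Delta^\top H(y+s\theta\Delta)\Delta&\le(1-\theta)\,w^\top H_sz+4\theta\,w^\top H_sz\\
&\le(1-\theta)(z-x)^\top H_s(z-x)+2(1-\theta)\,w^\top H_sx+4\theta\,w^\top H_sz .
\end{aligned}
$$
By (6), the sum of the last two terms, multiplied by $1-s$, is at most $9|w|$.

Multiply the inequality by $\theta^2(1-s)$ and integrate over $s\in[0,1]$. Since $x'-y=\theta\Delta$ and $x-y=\theta(x-z)$, Taylor's formula yields
$$D_f(x',y)\le(1-\theta)D_f(x,y)+9\theta^2|w|.$$
Finally $|w|\le4\,\mathrm{KL}(z'\|z)$, because $(1+t)\log(1+t)-t\ge t^2/4$ on $(-1,1]$. ∎

### 3.3 The objective value

By Lemma 5, Lemma 6 applies at every step. Since $36A_{k+1}\theta_k^2\le36/K\le1$, it gives
$$A_{k+1}D_f(x_{k+1},y_k)\le A_kD_f(x_k,y_k)+\mathrm{KL}(z_{k+1}\|z_k).$$
Let $\ell_k(u)=f(y_k)-\langle g(y_k),u-y_k\rangle$ be the tangent function at $y_k$. It is affine, so $A_{k+1}\ell_k(x_{k+1})=A_k\ell_k(x_k)+a_k\ell_k(z_{k+1})$. Adding this identity gives
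$$A_{k+1}f(x_{k+1})\le A_kf(x_k)+a_k\ell_k(z_{k+1})+\mathrm{KL}(z_{k+1}\|z_k).$$

The point $z_{k+1}$ minimizes $a_k\ell_k(u)+\mathrm{KL}(u\|z_k)$ over $u\ge\delta$. By first-order optimality, the value at any $u\ge\delta$ exceeds the minimum by at least $\mathrm{KL}(u\|z_{k+1})$. Thus, for all $u\ge\delta$,
$$A_{k+1}f(x_{k+1})+\mathrm{KL}(u\|z_{k+1})\le A_kf(x_k)+\mathrm{KL}(u\|z_k)+a_k\ell_k(u).\tag{7}$$

Choose $v>0$ with $|v|\le M$ and $f(v)\le\delta$. By (A4), replacing $v$ by $\min(v,1)$ does not increase $f$, so assume $v\le1$. Put $u=\max(v,\delta)$. Then $u\le1$ and $|u|\le2M$. By convexity and (A4),
$$f(u)\le f(v)+\langle-g(u),u-v\rangle\le\delta+m^2\delta,$$
so $A_Nf(u)\le1$.

By (1), $A_Kf(x^\circ)\le KM/2$ and $\mathrm{KL}(u\|x^\circ)\le2M\Lambda+2M$. Summing (7) and using $\ell_k(u)\le f(u)$, we obtain
$$A_kf(x_k)+\mathrm{KL}(u\|z_k)\le\tfrac12KM+2M\Lambda+2M+1\le KM.\tag{8}$$
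This proves (2).

We also need a bound on $|z_k|$. Since $\mathrm{KL}(u\|z)=\mathrm{KL}(u\|z/2)+|z|/2-|u|\log2$, inequality (8) gives
$$|z_k|\le3KM.\tag{9}$$

### 3.4 The certificate

**Lemma 7.** *For $K<k<N$ we have $f(y_k)\le76E$, where $E=\max\{f(x_{k-1}),f(x_k)\}$.*

*Proof.* Put $\theta=\theta_{k-1}$. For $t\in[0,2]$ let $v_t=(1-t\theta)x_{k-1}+t\theta z_k$ and $\varphi(t)=f(v_t)$. Then $v_0=x_{k-1}$, $v_1=x_k$ and $v_{1+\beta_k}=y_k$. For $s\le t$ we have $v_t\ge(1-2\theta)v_s$, so (A2) gives $\varphi''(t)\le2\varphi''(s)$.

By convexity, $0\le\varphi\le E$ on $[0,1]$ and $\varphi'(1/2)\le2E$. For some $s\in[0,1/2]$,
$$\varphi''(s)/16=\varphi(0)-2\varphi(1/4)+\varphi(1/2)\le2E.$$
Hence $\varphi''\le64E$ on $[1/2,2]$. Taylor's formula at $1/2$ gives $\varphi\le E+3E+72E$ on that interval. ∎

Put $n=N/2\ge K+1$. Then $N^2/(8K)\le S\le A_N\le5A_{n-1}$.

The update of $z$ implies $a_kg_i(y_k)\le\log(z_{k+1,i}/z_{k,i})$. By convexity of $g_i$ and Lemma 5,
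$$g_i(\bar y)\le\frac1S\log\frac{z_{N,i}}{z_{n,i}}\le\frac\Lambda S\le\tau .$$
This is the first part of (3).

For the second part, apply (7) with the constant vector $u=\delta$. We have $y_k\le N$, so (A4) gives
$$\ell_k(\delta)\le f(y_k)+\kappa(y_k)+\delta m^2N.$$
Also $\mathrm{KL}(\delta\|z_n)\le|z_n|$. Summing over $n\le k<N$, we get
$$-\sum_ka_k\kappa(y_k)\le A_nf(x_n)+|z_n|+\sum_ka_kf(y_k)+S\delta m^2N .$$
By (8) and (9), the first two terms total at most $4KM$. By Lemma 7 and (8), the third is at most $76KMS/A_{n-1}\le380KM$. The last is at most $1$. So the right side is at most $385KM$, and dividing by $S$ completes the proof of Theorem 3. ∎

## 4. Proof of Theorem 1

### 4.1 Both problems are admissible

If $V$ is Hermitian and $0\preceq R\preceq R'$, then
$$0\le\operatorname{tr}(VRVR)\le\operatorname{tr}(VRVR')\le\operatorname{tr}(VR'VR').\tag{10}$$
We also use the operator monotonicity and operator concavity of the logarithm, and the data-processing inequality for relative entropy. For classical channels these are the scalar facts and the log-sum inequality.

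**Problem (C).** Put
$$f(x)=\operatorname{tr}X(x)\log X(x)-\sum_ix_i\operatorname{tr}W_i\log W_i-|x|.$$
Then $g_i(x)=D(W_i\|X(x))$. With $R_s=(X(x)+sI)^{-1}$,
$$H_{il}(x)=\int_0^\infty\operatorname{tr}(W_iR_sW_lR_s)\,ds\ \ge0 .$$
By (10) with $V=\sum_iv_iW_i$, the matrix $H(x)$ is positive semidefinite, and it decreases in the semidefinite order as $x$ increases. From $g(tx)=g(x)-\log t$ we get $H(tx)=H(x)/t$ and $H(x)x=1$. This proves (A1)–(A3).

Operator concavity makes $g_i$ convex. Nonnegativity of relative entropy, and operator monotonicity applied to $X(x)\succeq x_iW_i$, give
$$-\log|x|\le g_i(x)\le-\log x_i .$$
This proves (A4).

For a probability vector $p$ we have $f(tp)=t(\log t-1-\Phi(p))$, which is minimized at $t=e^{\Phi(p)}$. So we may take $M=e^C$. The function $\kappa(x)=-f(x)-|x|$ is concave, and $\kappa(tp)=t(\Phi(p)-\log t)$.

**Problem (L).** Put $f(x)=|x|-\sum_j\mu_j\log\det X_j(x)$. Then $g=r-1$, where
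$$r_i(x)=\sum_j\mu_j\,b_{ij}^\top X_j(x)^{-1}b_{ij},\qquad H_{il}(x)=\sum_j\mu_j\big(b_{ij}^\top X_j(x)^{-1}b_{lj}\big)^2 .$$
By (10), $H$ is again positive semidefinite and decreasing. From $r(tx)=r(x)/t$ we get $H(tx)=H(x)/t^2$ and $H(x)x=1+g(x)$. This proves (A1)–(A3).

For $b\ne0$, the quantity
$$\frac1{b^\top X^{-1}b}=\min\{v^\top Xv:\ v^\top b=1\}$$
is positive and concave in $X$. So each nonzero term of $r_i$ is log-convex, and hence so is $r_i$. Also $0<r_i(x)\le1/x_i$, since $X_j(x)\succeq x_ib_{ij}b_{ij}^\top$. This proves (A4).

The function $f(tp)=t-d\log t-d\,\Phi(p)$ is minimized at $t=d$, so we may take $M=d$. Here $\kappa(x)=d-|x|$.

In both problems $\kappa$ is concave, and $\kappa(x)\ge0$ implies $|x|\le M$. One query at $x/|x|$ determines $g(x)$.

### 4.2 The starting point

We average a few classical iterates, as in [6]. Let $h=g$ in (C) and $h=\log r$ in (L). In both cases $h_i$ is convex and has the same sign as $g_i$, and
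$$h_i(x)\le-\log x_i,\qquad h(tx)=h(x)-\log t.$$
With $s=\lceil\log_2m\rceil$, define
$$v^0=\frac1m,\qquad v^{t+1}=v^t\exp h(v^t),\qquad\bar v=\frac1s\sum_{t=0}^{s-1}v^t,\qquad x^\circ=2\bar v .$$
We check the four conditions in (1).

All $v^t$ are at most $1$, so $\delta\le2/(ms)\le x^\circ\le2$. By convexity,
$$h_i(\bar v)\le\frac1s\log\frac{v_i^s}{v_i^0}\le\log2.$$
Hence $g(x^\circ)\le0$.

Next we show that $\kappa(v^t)\ge0$ for all $t$. In (L) this holds because $|v^0|=1$ and $|v^t|=d$ for $t\ge1$. In (C) we have $\kappa(v^0)=\Phi(v^0)\ge0$, and data processing gives
$$\kappa(v^{t+1})=\sum_iv^{t+1}_i\log\frac{v_i^{t+1}}{v_i^t}-D\big(X(v^{t+1})\,\|\,X(v^t)\big)\ge0 .$$
By concavity $\kappa(\bar v)\ge0$. Thus $|\bar v|\le M$ and $|x^\circ|\le2M$.

The formulas for $\kappa$ now give $\kappa(x^\circ)\ge-2M$ in both problems. For every $u>0$, convexity and $g(x^\circ)\le0$ yield
$$f(x^\circ)-f(u)\le\langle g(x^\circ),u-x^\circ\rangle\le-\kappa(x^\circ)\le2M.$$
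So (1) holds.

### 4.3 The gap

Run the algorithm and return $p=\bar y/|\bar y|$. By (3) and concavity of $\kappa$,
$$g(\bar y)\le\tau\le1,\qquad\kappa(\bar y)\ge-3080\,\tau M .$$

In (C), $G(p)=g(\bar y)+\log|\bar y|$. Since $\max_iG_i(p)\ge C$, we have $|\bar y|\ge M/e$. Therefore
$$\operatorname{gap}(p)=\max_ig_i(\bar y)-\frac{\kappa(\bar y)}{|\bar y|}\le(1+3080e)\,\tau .$$

In (L), $|\bar y|=d-\kappa(\bar y)\le d(1+3080\tau)$. Therefore
$$\operatorname{gap}(p)=\frac{|\bar y|}d\max_ir_i(\bar y)-1\le(1+3080\tau)(1+\tau)-1 .$$

In both cases
$$\operatorname{gap}(p)\le10^4\,\frac{K^2}{N^2}=O\!\left(\frac{\log^2(mN)}{N^2}\right).$$
Let $N$ be the least even integer above $c\,\varepsilon^{-1/2}\log(m/\varepsilon)$, for a large absolute constant $c$. Then $N\ge2K+2$ and $\operatorname{gap}(p)\le\varepsilon$. The number of queries is $s+N-K\le N$. ∎

## 5. Proof of Theorem 2

We use a resisting oracle in the sense of Nemirovski and Yudin [16]. The inputs are arranged in groups around an odd cycle. Each group contains one special input, and consecutive special inputs are correlated. The adversary extends this chain by one link in each direction per query. The capacity depends on whether the chain closes up.

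We first use a continuous output space and then make it finite. Put
$$L=2T+3,\qquad\eta=10^{-5}L^{-2},\qquad R=\lceil2T/\eta^2\rceil .$$

### 5.1 The channels

The inputs form disjoint groups $V_k$, indexed by $k\in\mathbb Z/L\mathbb Z$. The group $V_0=\{i_0\}$ has one element and every other group has $R$ elements. So $m=O(T^6)$.

Let $\nu$ be the law with density $2\cos^2(\pi t)$ on $[-\frac12,\frac12]$. It has mean zero and variance
$$\sigma^2=\frac1{12}-\frac1{2\pi^2}>\frac1{32}.$$

The output space is a disjoint union of $L$ blocks. Block $k$ consists of pairs $(\xi,\zeta)$ with $\xi\in[-\frac12,\frac12]^{V_k}$ and $\zeta\in[-\frac12,\frac12]^{V_{k+1}}$. It carries a probability measure $Q_k$ under which $\xi$ has independent coordinates of law $\nu$, and so does $\zeta$. The adversary chooses only the coupling of $\xi$ with $\zeta$.

Put $Q=\frac1L\sum_kQ_k$. On block $k$ define
$$\rho_i=\begin{cases}\frac L2(1+\xi_i),&i\in V_k,\\[2pt] \frac L2(1-\zeta_i),&i\in V_{k+1},\\[2pt]0,&\text{otherwise,}\end{cases}\qquad\qquad\rho_p=\sum_ip_i\rho_i .$$
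The channel has rows $W_i=\rho_iQ$. These are probability measures. The number $D_0=\int\rho_i\log\rho_i\,dQ$ depends neither on $i$ nor on the couplings. The instance of (L) has $\mu=Q$ and $b_i^2=\rho_i$.

Writing $pW=\rho_pQ$, the two objectives are
$$\Phi_{\rm C}(p)=D_0-D(pW\|Q),\qquad\Phi_{\rm L}(p)=-D(Q\|pW).\tag{11}$$
In either problem, the answer to a query $p$ is determined by $D_0$ and the $Q$-integrals of
$$\rho_i\log\rho_p,\qquad\rho_i/\rho_p,\qquad\log\rho_p .\tag{12}$$
These functions are bounded because $p>0$.

### 5.2 Linking two inputs without changing earlier answers

Call $i\in V_k$ *hidden* from the queries $p^1,\dots,p^t$ if there is $w\in\mathbb R^{V_k\setminus\{i\}}$ such that
$$\|w\|_2\le\eta,\qquad p_i^r=\sum_{l\in V_k\setminus\{i\}}w_lp_l^r\quad(1\le r\le t).$$
When $t=0$, every input is hidden.

**Lemma 8.** *If $t\le T$ and $k\ne0$, then $V_k$ contains a hidden input.*

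*Proof.* Let $P$ be the orthogonal projection of $\mathbb R^{V_k}$ onto the span of the restrictions of the queries. Since $\operatorname{tr}P\le T$, some $i$ has $P_{ii}\le\eta^2/2$. Take $w_l=P_{il}/(1-P_{ii})$. The required equations hold because $P$ fixes each restricted query. Finally $\|w\|_2^2=P_{ii}/(1-P_{ii})\le\eta^2$. ∎

**Lemma 9.** *Let $i\in V_k$ and $j\in V_{k+1}$ be hidden from $p^1,\dots,p^t$. There is a coupling $Q_k$ with $Q_k(\xi_i\ne\zeta_j)\le7\eta$ under which the functions (12), for $p=p^1,\dots,p^t$, have the same integrals as under the independent coupling.*

*Proof.* Let
$$Y=\Big(\sum_{l\in V_k}p^r_l\xi_l\Big)_{r\le t},\qquad Z=\Big(\sum_{l\in V_{k+1}}p^r_l\zeta_l\Big)_{r\le t}.$$
We first show that $Y$ carries little information about $\xi_i$. Since $i$ is hidden, $Y$ is a function of $\xi_{-i}+\xi_iw$, where $\xi_{-i}$ denotes the remaining coordinates.

Let $\Psi$ be the square root of the density of $\xi_{-i}$, extended by zero. It is a product of factors $\sqrt2\cos(\pi t_l)$ on the cube, so it is Lipschitz. For every vector $h$,
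$$\|\Psi(\cdot-h)-\Psi\|_{L^2}\le\|h\cdot\nabla\Psi\|_{L^2}=\pi\|h\|_2 .$$
By Cauchy–Schwarz, total variation distance is at most the $L^2$ distance between the square roots of the densities. Hence the conditional laws of $Y$, given any two values of $\xi_i$, are within $\pi\eta$ in total variation. The joint law of $(\xi_i,Y)$ is therefore within $\pi\eta$ of the product of its marginals. Equivalently,
$$\mathbb E\ \mathrm{TV}\big(\mathrm{law}(\xi_i\mid Y),\nu\big)\le\pi\eta .$$
The same holds for $\zeta_j$ and $Z$. For $t=0$ both statements are trivial.

Now draw $Y$ and $Z$ independently. Given them, draw $(\xi_i,\zeta_j)$ from a maximal coupling of $\mathrm{law}(\xi_i\mid Y)$ and $\mathrm{law}(\zeta_j\mid Z)$. Complete $\xi$ from its conditional law given $(Y,\xi_i)$, and $\zeta$ from its conditional law given $(Z,\zeta_j)$. By the triangle inequality, $\xi_i\ne\zeta_j$ has probability at most $2\pi\eta\le7\eta$.

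The conditional law of $\xi$ given $(Y,Z)$ is its original conditional law given $Y$. So $(\xi,Z)$ has the same law as under the independent coupling. The same is true of $(Y,\zeta)$. On block $k$, each $\rho_{p^r}$ is a function of $(Y,Z)$. Thus each function in (12) is a function of $(\xi,Z)$ or of $(Y,\zeta)$, and its integral is unchanged. ∎

We call the replacement of the independent coupling by this one *linking $i$ and $j$*.

### 5.3 The adversary

Start with all couplings independent. Choose any $i_1\in V_1$ and $i_{-1}\in V_{-1}$, and link each to $i_0$.

Before query $t$, the inputs $i_{-t},\dots,i_t$ form a linked chain whose two ends are hidden from $p^1,\dots,p^{t-1}$. On receiving $p^t$, the adversary does the following.

1. By Lemma 8, it chooses $i_{t+1}\in V_{t+1}$ and $i_{-t-1}\in V_{-t-1}$ hidden from $p^1,\dots,p^t$.
2. It links them to $i_t$ and $i_{-t}$ respectively, applying Lemma 9 to $p^1,\dots,p^{t-1}$. The two blocks involved were independent until now, so all earlier answers remain correct.
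3. It answers $p^t$ according to the current instance.

After $T$ queries every group has a special input, and only block $T+1$ is still independent. Call this the *open* instance. The two ends $i_{T+1}$ and $i_{-T-1}=i_{T+2}$ are hidden from all $T$ queries. Linking them gives the *closed* instance. Both instances are consistent with every answer.

### 5.4 The optimal values differ

**The closed instance.** Let $p^*$ be uniform on the $L$ special inputs. On block $k$,
$$\rho_{p^*}=1+\tfrac12(\xi_{i_k}-\zeta_{i_{k+1}})\in[\tfrac12,\tfrac32].$$
So $\int(\rho_{p^*}-1)^2\,dQ\le2\eta$. On $[\frac12,\frac32]$, both $t\log t-t+1$ and $t-1-\log t$ are at most $(t-1)^2$. Hence
$$D(p^*W\|Q)\le2\eta,\qquad D(Q\|p^*W)\le2\eta.\tag{13}$$

**The open instance.** We construct a bounded function that separates $Q$ from all rows. Number the blocks $0,\dots,L-1$, and let $\psi=(-1)^k$ on block $k$. Each row puts mass $1/2$ on each of two adjacent blocks. Since $L$ is odd,
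$$\int\psi\,dQ=\frac1L,\qquad\int\psi\,dW_l=\mathbf 1[l=i_0].$$

Let $v=\xi_{i_k}$ on block $k$ for $0\le k\le T+1$, and let $v=0$ on the other blocks. Then $\int v\,dQ=0$. For $l\in V_k$, the contributions to $\int v\,dW_l$ are as follows.

* If $0\le k\le T+1$, block $k$ contributes $\frac12\mathbb E[(1+\xi_l)\xi_{i_k}]=\frac{\sigma^2}2\mathbf 1[l=i_k]$.
* If $1\le k\le T+1$, block $k-1$ contributes $-\frac12\mathbb E[\zeta_l\xi_{i_{k-1}}]$. This block is linked, so the contribution is within $2\eta$ of $-\frac{\sigma^2}2\mathbf 1[l=i_k]$.
* If $k=T+2$, block $T+1$ contributes $0$, because it is independent.

All other contributions vanish. So $\int v\,dW_l$ is within $2\eta$ of $\frac{\sigma^2}2\mathbf 1[l=i_0]$.

The function $\phi=\frac{\sigma^2}2\psi-v$ therefore satisfies
$$\|\phi\|_\infty\le1,\qquad\int\phi\,dQ\ge\frac1{64L},\qquad\Big|\int\phi\,dW_l\Big|\le2\eta\quad\text{for all }l .$$
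For every probability vector $p$, it follows that
$$\|pW-Q\|_1\ge\frac1{64L}-2\eta\ge\frac1{100L}.$$
By Pinsker's inequality,
$$D(pW\|Q)\ge5\eta,\qquad D(Q\|pW)\ge5\eta.\tag{14}$$

By (11), (13) and (14), the optimal values of the two instances differ by at least $3\eta$, for both (C) and (L).

### 5.5 Finite output alphabets

We use Richter's form of Carathéodory's theorem [19]: given a probability measure and $q$ integrable real functions, some probability measure with at most $q+1$ atoms gives them the same integrals.

Apply this to each of the two measures $Q$, with the following $O(mT)$ functions:

* the functions (12) for the $T$ queries;
* $\rho_i$, $\rho_i\log\rho_i$ and $\rho_i\phi$ for all $i$;
* $\phi$ and $(\rho_{p^*}-1)^2$.

If $Q'$ is the resulting measure, the rows $\rho_iQ'$ form a discrete memoryless channel with $O(T^7)$ outputs. The answers to the queries, identity (11), and the bounds (13) and (14) depend only on the preserved integrals and on pointwise bounds. So they all remain valid.

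Splitting an output symbol into equal parts changes neither objective. We can thus give both instances the same output alphabet, fixed in advance. This proves Theorem 2. ∎

## 6. Scope

The upper and lower bounds differ by the factor $\log(m/\varepsilon)$, and I do not know its correct form. The lower bound concerns deterministic algorithms in the query model of Section 1.1. It does not cover randomized algorithms, algorithms that read the matrix in other ways, or D-optimal design. The constants in the upper bound are large and have not been optimized, so the result is a worst-case guarantee and not a claim about practical speed.

## References

1. J. M. Aguirre and D. M. Ostrovskii, Entropy-smooth convex optimization cannot be accelerated, arXiv:2607.27476, 2026.
2. Z. Allen-Zhu and L. Orecchia, Nearly linear-time packing and covering LP solvers, *Math. Program.* 175, 2019.
3. S. Arimoto, An algorithm for computing the capacity of arbitrary discrete memoryless channels, *IEEE Trans. Inf. Theory* 18, 14–20, 1972.
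4. A. Auslender and M. Teboulle, Interior gradient and proximal methods for convex and conic optimization, *SIAM J. Optim.* 16, 2006.
5. R. E. Blahut, Computation of channel capacity and rate-distortion functions, *IEEE Trans. Inf. Theory* 18, 460–473, 1972.
6. M. B. Cohen, B. Cousins, Y. T. Lee and X. Yang, A near-optimal algorithm for approximating the John ellipsoid, *COLT*, 2019.
7. T. M. Cover, An algorithm for maximizing expected log investment return, *IEEE Trans. Inf. Theory* 30, 1984.
8. R.-A. Dragomir, A. B. Taylor, A. d'Aspremont and J. Bolte, Optimal complexity and certification of Bregman first-order methods, *Math. Program.* 194, 2022.
9. M. Fasoulakis, K. Varsos and A. Traganitis, Revisit the Arimoto–Blahut algorithm: new analysis with approximation, arXiv:2407.06013.
10. F. Hanzely, P. Richtárik and L. Xiao, Accelerated Bregman proximal gradient methods for relatively smooth convex optimization, *Comput. Optim. Appl.* 79, 2021.
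11. K. He, J. Saunderson and H. Fawzi, A Bregman proximal perspective on classical and quantum Blahut–Arimoto algorithms, arXiv:2306.04492.
12. X. Li, J. Yu, J. Jiang, J. Gao and A. Han, Beyond averaging in John ellipsoid approximation: high-accuracy algorithms in the leverage-score model, arXiv:2606.20082, 2026.
13. G. Matz and P. Duhamel, Information geometric formulation and interpretation of accelerated Blahut–Arimoto-type algorithms, *IEEE Information Theory Workshop*, 2004.
14. H. Nagaoka, Algorithms of Arimoto–Blahut type for computing quantum channel capacity, *IEEE ISIT*, 1998.
15. K. Nakagawa, Y. Takei, S. Hara and K. Watabe, Analysis of the convergence speed of the Arimoto–Blahut algorithm by the second-order recurrence formula, *IEEE Trans. Inf. Theory* 67, 6810–6831, 2021.
16. A. S. Nemirovski and D. B. Yudin, *Problem Complexity and Method Efficiency in Optimization*, Wiley, 1983.
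17. Yu. Nesterov, A method for solving the convex programming problem with convergence rate $O(1/k^2)$, *Soviet Math. Dokl.* 27, 1983.
18. N. Ramakrishnan, R. Iten, V. B. Scholz and M. Berta, Computing quantum channel capacities, arXiv:1905.01286.
19. H. Richter, Parameterfreie Abschätzung und Realisierung von Erwartungswerten, *Bl. Dtsch. Ges. Versicherungsmath.* 3, 1957.
20. T. Sutter, D. Sutter, P. Mohajerin Esfahani and J. Lygeros, Efficient approximation of channel capacities, arXiv:1407.7629.
21. Y. Yamashita, S. Takahashi and A. Takeda, Accelerated Bregman proximal gradient methods from dual geometric perspectives, arXiv:2609.34773, 2026.
22. Y. Yu, Squeezing the Arimoto–Blahut algorithm for faster convergence, *IEEE Trans. Inf. Theory* 56, 2010; arXiv:0906.3849.
23. R. Zhao, The generalized multiplicative gradient method for a class of convex optimization problems over symmetric cones, arXiv:2207.13198.
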